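\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\g}{{\rm g}}
\renewcommand{\l}{\lambda}
\newcommand{\eps}{\epsilon}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\er}{{\mathbf e}_r}
\newcommand{\et}{{\mathbf e}_\theta}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Spectral clusters on singular surfaces]
{Sharp $L^p$ bounds on spectral clusters\\
for surfaces of bounded integral curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove $L^p$ bounds for unit width spectral clusters on compact surfaces whose curvature is only a finite measure, assuming that there are no cusps. The exponents are optimal for this class at every $2\le p\le\infty$, and there is no logarithmic loss at the critical index $p=8$. The result covers all closed convex surfaces, and the Neumann and Dirichlet problems on all bounded convex planar domains.
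\end{abstract}

\maketitle

\section{Introduction}

Let $(M,\g_0)$ be a smooth, closed, connected Riemannian surface, with Laplacian $\Delta_0$, area element $dA_0$ and Gauss curvature $K_0$. Let $\g=\rho\,\g_0$, where $\log\rho\in L^1(M)$, and set $dA=\rho\,dA_0$. The curvature of $\g$ is the distribution
\[
\omega=K_0\,dA_0-\tfrac12\Delta_0\log\rho\,.
\]
One says that $(M,\g)$ has \emph{bounded integral curvature} if $\omega$ is a finite signed measure, and that it has \emph{no cusps} if $\omega(\{x\})<2\pi$ for every $x$. By work of Reshetnyak and Huber, this is the analytic description of Alexandrov's surfaces of bounded curvature; see \cite{Re}. The class contains the boundary of every convex body in $\R^3$, as well as the double of every smooth surface with boundary. Cone points may be dense, and $\rho$ may be unbounded on every open set.

The eigenfunctions of $\g$ are the solutions in $H^1(M)$ of
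\[
\Delta_0\phi+\l^2\rho\,\phi=0\,.
\]
In the absence of cusps, Jensen's inequality applied to the logarithmic potential of $\omega$ shows that $\rho\in L^q$ for some $q>1$. Hence $L^2(M,dA)$ has an orthonormal basis of real, continuous eigenfunctions $\phi_j$, whose frequencies $\l_j\ge0$ tend to infinity. Our main result is the following, in which all norms refer to $dA$.

\begin{theorem}\label{t:main}
Suppose that $(M,\g)$ has bounded integral curvature and no cusps. There is a constant $C$ such that, whenever $\l\ge1$ and
\[
u=\sum_{\l_j\in[\l,\l+1]}c_j\,\phi_j\,,
\]
we have
\begin{align}
\|u\|_{L^p(M)}&\le C\,\l^{\frac12-\frac2p}\,\|u\|_{L^2(M)}\,,&8&\le p\le\infty\,,\label{high}\\
\|u\|_{L^p(M)}&\le C\,\l^{\frac23(\frac12-\frac1p)}\,\|u\|_{L^2(M)}\,,&2&\le p\le8\,.\label{low}
\end{align}
\end{theorem}

By reflection, the same bounds hold for the Neumann and Dirichlet problems on a Jordan domain whose boundary has finite total curvature and positive interior angles. This is Theorem \ref{t:domain}, and it includes every bounded convex domain. No exponent in \eqref{high} or \eqref{low} can be lowered. On the unit disc, and hence on its double, the radial eigenfunctions saturate \eqref{high}, and Grieser \cite{Gr} observed that the whispering gallery modes saturate \eqref{low}. See \cite{Ch} for a recent study of the disc.

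We describe the earlier results in two dimensions. For smooth metrics, Sogge \cite{So} proved \eqref{high} on the larger range $6\le p\le\infty$, and Smith \cite{Sm1} extended this to $C^{1,1}$ metrics. Smith and Sogge \cite{SmSo} proved \eqref{high} and \eqref{low} for smooth surfaces with smooth boundary. For Lipschitz metrics, Smith \cite{Sm} obtained the cases $p\le6$ and $p=\infty$, and Koch, Smith and Tataru \cite{KST} obtained the remaining ones, with a logarithmic loss for $6<p\le8$. On the H\"older scale one cannot go further, since for $C^s$ coefficients with $s<1$ even the $L^\infty$ bound fails \cite{KST1}.

A metric with a cone point is not continuous and nondegenerate in any coordinates, so none of these results applies to it. Blair, Ford and Marzuola \cite{BFM} treated polygons, and flat surfaces with finitely many cone points, by means of the explicit wave kernel of a flat cone. In that case Sogge's stronger estimates hold. The question that remains is what happens when curvature and corners are both present, or when singular points accumulate, as they do on a general convex surface. We know of no earlier proof of \eqref{high}, even at $p=\infty$, for general convex surfaces or for the Neumann problem on general convex domains. Theorem \ref{t:main} answers the question under a hypothesis on the curvature which is invariant under scaling.

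Our strategy resembles that of \cite{KST} in outline. There a parametrix is available only for very short times. To pass to unit time, the authors count how often the wave can concentrate in a \emph{bush} of packets. The count is derived from energy flow estimates, which use just one derivative of the metric and so remain valid after the parametrix has failed. We also prove an energy flow estimate, deduce from it a bound on the number of concentrations, and sum over these.

There are two main differences. First, $\nabla\log\rho$ is now a superposition of the fields $(z-y)/|z-y|^2$, whose integrals in absolute value along lines are not uniformly bounded. The Lipschitz energy estimate therefore diverges logarithmically. However, if momentum is measured in an orthonormal frame, then the force due to an atom of curvature at $y$ is an average of momentum fluxes across rays from $y$. We bound these fluxes together with the energy. Second, we have no wave packet decomposition. The analogue of the bush count is a bound on the Dirichlet integral of the energy density, and curvature enters this bound only through its total mass.

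Several of the tools are borrowed from elsewhere. The radial multipliers go back to Rellich and Morawetz, and are used in the manner of Perthame and Vega \cite{PeV}. The functional which measures energy overlap is a covariant form of the interaction functionals of Planchon--Vega \cite{PlV} and Colliander--Grillakis--Tzirakis \cite{CGT}. That an interaction estimate gives an $L^8$ bound for the one dimensional Schr\"odinger equation was shown in \cite{CHVZ}, and the role of the determinant of the stress tensor was emphasized by Serre \cite{Se}. Bochner's formula for a similar energy density was used by Dong \cite{Do}. The final summation is a weighted version of the Meyers--Ziemer trace inequality \cite{MZ}.

The argument is specific to two dimensions. The constant in Theorem \ref{t:main} depends on the surface, and we do not claim that it is controlled by the total curvature alone.

In section \ref{s:argument} we reduce Theorem \ref{t:main} to an energy flow estimate, Proposition \ref{p:flow}, and a counting estimate, Proposition \ref{p:count}. Section \ref{s:local} contains the bounds needed on the scale of one wavelength. The two propositions are proved in sections \ref{s:flow} and \ref{s:count}, and section \ref{s:domain} treats planar domains.

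\section{The argument}\label{s:argument}

By H\"older's inequality it is enough to prove \eqref{high} for $p=8$ and $p=\infty$, and we may take $u$ real. Both cases follow from a local statement. We write $D(p,t)$ for the Euclidean disc of center $p$ and radius $t$, $dz$ for Lebesgue measure, and $\|\nu\|$ for the total variation of a measure.

\begin{theorem}\label{t:local}
For each $\beta>-1$ there are $\eps,\l_0,C>0$ with the following property. Let $\nu$ be a signed measure supported in $\{|y|\le8\}$ with $\|\nu\|\le\eps$. Let $\l\ge\l_0$, and set
\[
\mu=\beta\delta_0+\nu\,,\qquad n(z)=\l\exp\int\log|z-y|\,d\mu(y)\,.
\]
Suppose that $B\ge1$, and that real functions $u\in H^1$ and $\eta$ satisfy, on $D(0,4)$,
\begin{gather}
\Delta u+n^2u=n^2\eta\,,\qquad |u|\le B\,,\qquad|\eta|\le B\,,\label{hyp1}\\
\int\bigl(n^2u^2+u^2+|\nabla u|^2\bigr)\,dz\le\l\,,\qquad\int n^2\eta^2\,dz\le\l^{-1}.\label{hyp2}
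\end{gather}
Then
\begin{equation}\label{local}
\sup_{D(0,\frac12)}|u|\le\tfrac12B+C\,,\qquad\int_{D(0,\frac12)}n^2u^8\,dz\le CB^8.
\end{equation}
\end{theorem}

{\bf Step 1:} {\em Reduction to a perturbed cone.}
We deduce Theorem \ref{t:main} from Theorem \ref{t:local}. Fix $x_0\in M$. In an isothermal coordinate for $\g_0$ centered at $x_0$ we have $\g=\exp(2\Phi)|dz|^2$, with $-\Delta\Phi=\omega$. Put $\beta=-\omega(\{x_0\})/2\pi>-1$, and let $\nu_r$ be the restriction of $-\omega/2\pi$ to $0<|y|<8r$. Then
\[
\Phi=\beta\log|z|+\int\log|z-y|\,d\nu_r(y)+H_r\,,
\]
with $H_r$ harmonic on $D(0,8r)$. As $r\to0$ we have $\|\nu_r\|\to0$. Comparison with a fixed radius $r_0$, and dominated convergence, also give
\[
r\sup_{D(0,6r)}|\nabla H_r|\le Cr+C\int_{8r\le|y|<8r_0}\frac r{|y|}\,d|\omega|(y)\longrightarrow0\,.
\]
Multiply $H_r-H_r(0)$ by a cutoff at scale $r$, equal to $1$ on $D(0,4r)$ and supported in $D(0,5r)$. The product is the logarithmic potential of a measure in $D(0,5r)$ whose total variation tends to $0$. We fix $r$ small and dilate. This gives a chart $D(0,4)$ in which
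\[
\g=b^2\exp\Bigl(2\int\log|z-y|\,d\mu(y)\Bigr)|dz|^2,
\]
where $b>0$ is a constant and $\mu$ is as in Theorem \ref{t:local}. Finitely many of the discs $D(0,\frac12)$ cover $M$.

Bounded values of $\l$ involve only finitely many eigenfunctions, so let $\l$ be large. Consider the real clusters $u$ with $\|u\|_{L^2(M)}\le c_0\l^{-1/2}$. Let $B$ be the larger of $1$ and the supremum of their $L^\infty$ norms, which is finite. For such a cluster, put $\eta=\sum c_j(1-\l_j^2/\l^2)\phi_j$. Then $\|\eta\|_{L^2}\le3\l^{-1}\|u\|_{L^2}$, so that $|\eta|\le B$.

We apply Theorem \ref{t:local} in each chart, with $b\l$ in place of $\l$, so that $n^2dz=\l^2dA$. Condition \eqref{hyp2} holds if $c_0$ is small, by the conformal invariance of the Dirichlet integral and the Poincar\'e inequality. The first bound in \eqref{local} shows that $B\le\frac12B+C$, so $B$ is bounded independently of $\l$. The second then gives $\l^2\int u^8\,dA\le C$. These are the cases $p=\infty$ and $p=8$ of \eqref{high}.

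It remains to prove Theorem \ref{t:local}. From here on, the constants implied by $\lesssim$ and $\approx$ depend only on $\beta$. In particular they do not depend on $\eps$, which is chosen at the end. Fix $\kappa\in(0,\frac12]$ with $2\kappa\le1+\beta\le(2\kappa)^{-1}$, and assume $\eps\le\kappa/8$. Then
\begin{equation}\label{mass}
\|\mu_-\|\le1-\kappa\,,\qquad1+\|\mu_+\|\le\kappa^{-1}.
\end{equation}

{\bf Step 2:} {\em The local wavelength.}
The size of $D(z,t)$ in the metric $n^2|dz|^2$ is measured by
\[
m(z,t)=\l t\,\exp\int\log\max(t,|z-y|)\,d\mu(y)\,.
\]
By \eqref{mass}, $\partial\log m/\partial\log t=1+\mu(D(z,t))$ lies in $[\kappa,\kappa^{-1}]$. The equation $m(z,\ell(z))=1$ therefore defines a positive continuous function $\ell$ on $\R^2$. We put
\[
\ell_0=\ell(0)\,,\qquad\ell_*(z)=\min(\ell(z),|z|)\,,\qquad d_p(z)=|z-p|+\ell(p)\,.
\]
If $|z-p|\le t$, then $m(z,t)\approx m(p,t)$. Taking $t=d_p(z)$ gives $m(z,t)\gtrsim(t/\ell(p))^\kappa$, and hence
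\begin{equation}\label{ell}
\frac{\ell(z)}{d_p(z)}\lesssim\Bigl(\frac{\ell(p)}{d_p(z)}\Bigr)^{\kappa^2}.
\end{equation}
Using this also with $z$ and $p$ exchanged, we see that $d_p(z)\approx d_z(p)$, and that $\ell(z)\approx\ell(p)$ when $|z-p|\lesssim\ell(p)$. For $|z|\le8$ we have $m(z,1)\approx\l$, so $\ell(z)\le\frac1{10}$ there if $\l_0$ is large.

{\bf Step 3:} {\em Regularization of the metric.}
We spread each part of $\nu$ over one wavelength, and leave the atom $\beta\delta_0$ as it is. Let $U$ be the logarithmic potential of a smooth radial probability density supported in the unit disc. Thus $U=\log|z|$ for $|z|\ge1$. Set
\[
U_y(z)=\log\ell(y)+U\Bigl(\frac{z-y}{\ell(y)}\Bigr),\qquad V=\int U_y\,d\nu(y)\,,\qquad N=\l|z|^\beta\exp V\,.
\]
Then $V$ is the logarithmic potential of a smooth measure $\bar\nu$, supported in $D(0,9)$, with $\|\bar\nu\|\le\eps$. The measure $\bar\mu=\beta\delta_0+\bar\nu$ again satisfies \eqref{mass}. Since $U_y(z)=\log d_y(z)+O(1)=\log\max(\ell(z),|z-y|)+O(1)$, the definition of $\ell$ gives
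\begin{equation}\label{Nsize}
N\ell\approx\bigl(|z|/d_0(z)\bigr)^\beta.
\end{equation}
In particular $N^{-1}\approx\ell\approx\ell_*$ for $|z|\ge\ell_0$, and $N\ell_*\lesssim1$ everywhere. Also
\begin{equation}\label{gradV}
|\nabla V(z)|\lesssim\int\frac{d|\nu|(y)}{d_y(z)}\lesssim\frac\eps{\ell(z)}\,.
\end{equation}

\begin{lemma}\label{l:elliptic}
For $1\le q\le4$,
\begin{equation}\label{nN}
\int N^2\,\bigl|\,n^2/N^2-1\,\bigr|^q\,dz\lesssim\eps\,.
\end{equation}
The function $u$ belongs to $W^{2,4}_{\rm loc}$ on $0<|z|<3$. There is $\alpha=\alpha(\beta)>0$ such that, for $|p|\le2$ and $|z-p|\le\ell(p)$,
\begin{equation}\label{grad}
|\nabla u(p)|\lesssim\frac B{\ell_*(p)}\quad(p\ne0)\,,\qquad|u(z)-u(p)|\lesssim B\Bigl(\frac{|z-p|}{\ell(p)}\Bigr)^\alpha.
\end{equation}
\end{lemma}

This is proved in section \ref{s:local}.

{\bf Step 4:} {\em Energy density and momentum flux.}
Let $\chi$ be smooth and nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. We cut $u$ off at the edge of the chart, and then at the vertex:
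\[
v=\chi(|z|)\,u\,,\qquad w=\bigl(1-\chi(|z|/\ell_0)\bigr)v\,.
\]
Thus $w\in W^{2,4}$ is supported in $\ell_0\le|z|\le2$. Define the energy densities
\[
E=\ell\,\bigl(N^2v^2+|\nabla v|^2\bigr)\,,\qquad e=w^2+N^{-2}|\nabla w|^2,
\]
and the stress tensor of $w$, together with its cofactor matrix,
\[
S=N^{-1}\Bigl(\nabla w\otimes\nabla w+\tfrac12\bigl(N^2w^2-|\nabla w|^2\bigr)I\Bigr),\qquad A=(\tr S)I-S\,.
\]
By \eqref{Nsize} and \eqref{grad},
\begin{equation}\label{pointwise}
e\lesssim B^2,\qquad|S|+|A|\lesssim Ne\lesssim\min\bigl(E,\,B^2/\ell\bigr)\,.
\end{equation}
The two quantities to be estimated are
\[
\cM=\sup_{p}\,\sup_{t\ge\ell(p)}\frac1t\int_{D(p,t)}E\,dz\,,\qquad
\cF=\sup_{p,q}\,\Bigl|\int_{[p,q]}A\tau\,ds\Bigr|\,,
\]
where $p,q$ range over $\R^2$, and $\tau$ is the unit tangent of the segment $[p,q]$. Up to a rotation by a right angle, $A\tau$ is $S$ applied to the unit normal. So $\cF$ is the largest flux of momentum across a segment. Both quantities are finite, and we set
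\[
\cQ=\cM+\cF+B^2,\qquad\cR=\cQ^{\frac12}+\eps\cQ\,.
\]

We record two facts about weights. By \eqref{pointwise}, $\int_{D(p,t)}Ne\,dz\lesssim\cQ t$ for all $p$ and all $t>0$. It follows that, for every positive measure $\sigma$ of mass at most $1-\kappa$,
\begin{equation}\label{jensen}
\int_{D(p,t)}Ne\,\exp\Bigl(\int\log_+\frac t{|z-y|}\,d\sigma(y)\Bigr)dz\lesssim\cQ t\,.
\end{equation}
Indeed, Jensen's inequality bounds the exponential by
\[
1+\frac1{1-\kappa}\int_{|z-y|<t}\Bigl(\frac t{|z-y|}\Bigr)^{1-\kappa}d\sigma(y)\,,
\]
and one then sums over dyadic annuli about $y$. Next, for $|z-p|\le t$,
\begin{equation}\label{Nlocal}
N(z)\approx N_{p,t}\,\exp\Bigl(-\int\log_+\frac t{|z-y|}\,d\bar\mu(y)\Bigr),
\end{equation}
where $N_{p,t}=\l\exp\int\log\max(t,|p-y|)\,d\bar\mu(y)$.

{\bf Step 5:} {\em Summation over the concentration sets.}
The proof rests on two propositions. The first limits the energy which can be gathered into one disc.

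\begin{proposition}\label{p:flow}
We have $\cM\lesssim\cR$ and $\cF\lesssim\cR+B^2$.
\end{proposition}

The second limits the number of places at which this can happen.

\begin{proposition}\label{p:count}
We have $\displaystyle\int|\nabla e|^2\,dz\lesssim\cQ^2$.
\end{proposition}

The following comparison with \cite{KST} is for orientation only. A bush of aperture $\vartheta$, carrying a fraction $\mathsf m$ of the energy, raises $e$ to height $\mathsf m\vartheta$ on a rectangle of $\vartheta^{-1}$ by $\vartheta^{-2}$ wavelengths. It contributes $\mathsf m^2\vartheta$ to $\int|\nabla e|^2$. Proposition \ref{p:count} thus allows about $\mathsf m^{-2}\vartheta^{-1}$ bushes, which is the count in \cite{KST} without its logarithm.

Assume both propositions. The first gives $\cQ\lesssim\cQ^{1/2}+\eps\cQ+B^2$. For small $\eps$, therefore,
\begin{equation}\label{closed}
\cQ\lesssim B^2,\qquad\cM\lesssim B+\eps B^2.
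\end{equation}
Let $|p|\le\frac12$. By \eqref{grad} there is $\delta=\delta(\beta)\in(0,1)$ such that $|u-u(p)|\le B/4$ on $D=D(p,\delta\ell(p))$. We have $\int_DN^2u^2\lesssim\cM$, and $\int_DN^2\gtrsim1$ by \eqref{Nsize}. Hence $|u(p)|\le B/4+C\cM^{1/2}$. After a final decrease of $\eps$, this and \eqref{closed} give the first bound in \eqref{local}.

For the second, we claim that every bounded connected open set $O$ with smooth boundary satisfies
\begin{equation}\label{isop}
\int_ON^2e\,dz\lesssim\cQ\int_{\partial O}N\,ds\,.
\end{equation}
Let $t$ be the diameter of $O$, and let $p\in O$. By \eqref{Nlocal}, and \eqref{jensen} with $\sigma=\bar\mu_-$, the left side is $\lesssim\cQ\,tN_{p,t}$. After a rotation, $O$ projects onto an interval $J$ of length $t$ in the first axis. There is a point of $\partial O$ over each $x\in J$. So by \eqref{Nlocal} and Jensen's inequality on $J$,
\[
\int_{\partial O}N\,ds\gtrsim N_{p,t}\int_J\exp\Bigl(-\int\log_+\frac t{|x-y_1|}\,d\bar\mu_+(y)\Bigr)dx\ge tN_{p,t}\exp(-2\|\bar\mu_+\|)\,.
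\]
This proves \eqref{isop}.

Apply \eqref{isop} to the components of the regular superlevel sets of a function $0\le\Psi\in C_c^\infty$. The coarea formula gives $\int\Psi N^2e\lesssim\cQ\int N|\nabla\Psi|$. By mollification we may take $\Psi=e^3$, and then
\[
\int N^2e^4\lesssim\cQ\int Ne^2|\nabla e|\le\cQ\Bigl(\int N^2e^4\Bigr)^{\frac12}\Bigl(\int|\nabla e|^2\Bigr)^{\frac12}.
\]
Proposition \ref{p:count} and \eqref{closed} yield $\int N^2e^4\lesssim B^8$. Finally, by \eqref{Nsize} and \eqref{nN},
\[
\int_{D(0,\frac12)}n^2u^8\le\int N^2e^4+B^8\int|n^2-N^2|+B^8\int_{D(0,2\ell_0)}N^2\lesssim B^8.
\]
This proves Theorem \ref{t:local}.\qed

\section{Wavelength scale bounds}\label{s:local}

Here we prove Lemma \ref{l:elliptic}, and estimate the errors caused by the regularization and the cutoffs.

\begin{proof}[Proof of Lemma \ref{l:elliptic}]
We have $\log(n/N)=\int(\log|z-y|-U_y(z))\,d\nu(y)$. The integrand vanishes for $|z-y|\ge\ell(y)$, and elsewhere its modulus is at most $\log(C\ell(y)/|z-y|)$. The function $s\mapsto(\exp(2|s|)-1)^q$ is convex and vanishes at $0$, and $8|\nu|/\kappa$ has mass at most $1$. Jensen's inequality gives
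\[
\bigl|\,n^2/N^2-1\,\bigr|^q\lesssim\int_{|z-y|<\ell(y)}\Bigl(\frac{\ell(y)}{|z-y|}\Bigr)^{\kappa}d|\nu|(y)\,.
\]
By \eqref{Nsize}, on $D(y,2\ell(y))$ we have
\begin{equation}\label{Ncell}
\ell(y)^2N^2\lesssim1+\bigl(\ell(y)/|z|\bigr)^{2-4\kappa}.
\end{equation}
The exponents $\kappa$ and $2-4\kappa$ have sum less than $2$, so integration in $z$ proves \eqref{nN}.

By \eqref{hyp1}, $|u|\le B$ and $|\Delta u|\le2Bn^2$. On $D(p,\frac12\ell_*(p))$ we have $N\lesssim\ell_*(p)^{-1}$, so \eqref{nN} with $q=4$ bounds the integral of $n^8$ over this disc by $C\ell_*(p)^{-6}$. After rescaling to the unit disc, $\Delta u$ is $O(B)$ in $L^4$. The interior $W^{2,4}$ estimate gives the stated regularity and the first bound in \eqref{grad}.

For the second, rescale $D(p,2\ell(p))$ to unit size, and let $\tilde n,\tilde N$ be the rescalings of $\ell(p)n$ and $\ell(p)N$. Write
\[
\tilde n^2=\tilde N^{\frac32}\cdot\tilde N^{\frac12}(\tilde n/\tilde N)^2.
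\]
The second factor is bounded in $L^4$ by \eqref{nN} and \eqref{Ncell}. The first is bounded in $L^{4/(3-3\kappa)}$ by \eqref{Ncell}. So $\tilde n^2$ is bounded in $L^{q_0}$, where $q_0=4/(4-3\kappa)>1$. The interior $W^{2,q_0}$ estimate and Sobolev embedding give the H\"older bound.
\end{proof}

\begin{lemma}\label{l:source}
The functions $f_0=\Delta v+N^2v$ and $f=\Delta w+N^2w$ satisfy
\[
\int|f_0|\bigl(|v|+\ell_*|\nabla v|\bigr)\lesssim\cR\,,\qquad\int|f|\,e^{\frac12}\lesssim\cR+B^2,\qquad\int N^{-2}f^2\lesssim B^2.
\]
\end{lemma}

\begin{proof}
Writing $\chi$ for $\chi(|z|)$, we have $f_0=\chi n^2\eta+(N^2-n^2)v+[\Delta,\chi]u$. Where $n>2N$ we have $n^2\lesssim|n^2-N^2|$. Hence
\begin{equation}\label{fzero}
|f_0|\lesssim\chi\,n\min(n,N)|\eta|+B\,|n^2-N^2|+\bigl|[\Delta,\chi]u\bigr|\,.
\end{equation}
Put $v_*=|v|+\ell_*|\nabla v|$, so that $e^{1/2}\lesssim v_*\lesssim B$. Since $N\ell_*\lesssim1$, the first term in \eqref{fzero} contributes to $\int|f_0|v_*$ at most a multiple of $\|n\eta\|_{L^2}(\|nv\|_{L^2}+\|\nabla v\|_{L^2})$. This is $O(1)$ by \eqref{hyp2}. The second contributes $O(\eps B^2)$ by \eqref{nN}.

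The third term is supported in $1\le|z|\le2$, and its $L^2$ norm is $O(\l^{1/2})$. On that annulus $v_*^2\approx e$. Moreover \eqref{Nlocal}, with $p=0$ and $t=2$, shows that there
\[
N^{-1}\lesssim\l^{-1}\exp\int\log_+\frac2{|z-y|}\,d|\bar\nu|(y)\,.
\]
By \eqref{jensen}, the integral of $e$ over the annulus is $O(\cQ/\l)$. So the third term contributes $O(\cQ^{1/2})$, and the first bound follows.

Next, $|f|\le|f_0|+CB\ell_0^{-2}1_{\{\ell_0\le|z|\le2\ell_0\}}$, and the last term contributes $O(B^2)$ to each of the other two integrals. This gives the second bound. For the third, apply \eqref{hyp2} to the first term in \eqref{fzero} and \eqref{nN} with $q=2$ to the second, and note that $[\Delta,\chi]u=O(BN)$ by \eqref{grad}.
\end{proof}

\section{Energy flow}\label{s:flow}

In this section we prove Proposition \ref{p:flow}. Differentiation shows that $\dv(NS)=f\nabla w+N^2w^2\,\nabla\log N$. Since $\tr S=Nw^2$, this is the same as
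\begin{equation}\label{momentum}
\dv S=A\,\nabla\log N+N^{-1}f\,\nabla w\,.
\end{equation}
Multiplying the equation for $w$ by $\varphi w$, with $\varphi$ Lipschitz, gives
\begin{equation}\label{lagrange}
\int\varphi\,\bigl(N^2w^2-|\nabla w|^2\bigr)=\int w\,\nabla\varphi\cdot\nabla w+\int\varphi fw\,.
\end{equation}
Away from the origin the same identities hold for $v$ and $f_0$. We write $S^0,A^0$ for the tensors formed from $v$.

The first lemma controls the terms produced by $V$.

\begin{lemma}\label{l:force}
Let $h$ be a vector field whose supremum, and whose variation along every line, are $O(1)$. Then
\begin{equation}\label{force}
\Bigl|\int h\cdot A\nabla V\,dz\Bigr|\lesssim\eps\cF\,.
\end{equation}
Moreover, for every $p$,
\begin{equation}\label{lower}
\int\frac{\ell E}{d_p^2}\,dz\lesssim\cM\,,\qquad\int\frac{\ell E}{d_p}\,|\nabla V|\,dz\lesssim\eps\cM\,.
\end{equation}
\end{lemma}

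\begin{proof}
In polar coordinates about $y$,
\begin{equation}\label{polar}
\int h\cdot A\,\frac{z-y}{|z-y|^2}\,dz=\int_{|\tau|=1}\int_0^\infty h(y+s\tau)\cdot A(y+s\tau)\tau\,ds\,d\tau\,.
\end{equation}
Integration by parts in $s$ bounds the inner integral by $C\cF$. Integrating against $d\bar\nu(y)$ proves \eqref{force}. By \eqref{ell}, the set where $d_p\approx2^j\ell(p)$ contributes $O(2^{-j\kappa^2}\cM)$ to the first integral in \eqref{lower}. The second bound follows from the first, by \eqref{gradV} and the inequality $(d_pd_y)^{-1}\le d_p^{-2}+d_y^{-2}$.
\end{proof}

The atom $\beta\delta_0$ is not small. We treat it exactly for multipliers centered at the origin, and keep the other multipliers away from it. A \emph{center} will be a point $p$ of one of two kinds, with the following associated data:
\[
\begin{array}{llll}
p=0:&a=1+\beta\,,&\zeta=1\,,&Z=0\,;\\[3pt]
|p|\ge4\ell_0:\quad&a=1\,,&\zeta=\chi(4|z-p|/|p|)\,,\quad&Z=\beta z/|z|^2.
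\end{array}
\]
In the second case $|z|\approx|p|$, $v=w$ and $N\approx1/\ell$ on the support of $\zeta$. Let $(r,\theta)$ be polar coordinates about $p$, with orthonormal frame $\er,\et$. In both cases
\begin{equation}\label{split}
\nabla\log N=\frac{a-1}r\,\er+\nabla V+Z\,.
\end{equation}
Write $S:\nabla h=\sum S_{ij}\partial_ih^j$. Since $A\er=S_{\theta\theta}\er-S_{r\theta}\et$, a field $h=h_1\er+h_2\et$ satisfies
\begin{multline}\label{frame}
S:\nabla h+\frac{a-1}r\,h\cdot A\er=S_{rr}\,\partial_rh_1+S_{r\theta}\,\partial_rh_2\\
+\frac{S_{r\theta}}r\,(\partial_\theta h_1-ah_2)+\frac{S_{\theta\theta}}r\,(\partial_\theta h_2+ah_1)\,.
\end{multline}

\begin{lemma}\label{l:morawetz}
We have $\cM\lesssim\cR$. There is $\Lambda=\Lambda(\beta)\ge2$ such that, for every center $p$,
\begin{equation}\label{angular}
\int_{r\ge\Lambda\ell(p)}\frac{\zeta\,|\et\cdot\nabla v|^2}{rN}\,dz\lesssim\cR\,.
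\end{equation}
\end{lemma}

\begin{proof}
Until $\Lambda$ is fixed, no constant depends on it. For $s\ge\Lambda\ell(p)$ let
\[
k=k_s(r)=\frac{r^a}{s^a+r^a}\,,\qquad\text{so that}\qquad k'=\frac ar\,k(1-k)\,.
\]
On the support of $\zeta$ we have
\begin{equation}\label{kbound}
\frac k{rN}\lesssim\frac\ell{d_p}\lesssim1\,,\qquad\frac k{rN}\lesssim\Bigl(\frac{\ell(p)}{r+s}\Bigr)^{\kappa^2}.
\end{equation}
For $r\le\ell(p)$ this holds because $rN\approx(r/\ell(p))^a$, by \eqref{Nsize}. For $r\ge\ell(p)$ it follows from $N\approx1/\ell$ and \eqref{ell}. In both cases we use $a\ge\kappa^2$.

Take $h=\zeta k\,\er$, and put $L=N^2v^2-|\nabla v|^2$. We have
\[
k'S^0_{rr}+\frac{ak}r\,S^0_{\theta\theta}=\frac{k'E}{2N\ell}+\frac{ak^2}{rN}\,|\et\cdot\nabla v|^2+\frac{ak}{2rN}\,L\,.
\]
Set
\[
I(s)=\int\frac{\zeta k_s'E}{N\ell}\,,\qquad J(s)=\int\frac{\zeta ak_s^2}{rN}\,|\et\cdot\nabla v|^2,\qquad\varphi=\frac{\zeta ak}{2rN}\,.
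\]
Pairing \eqref{momentum} for $v$ with $h$, and using \eqref{lagrange}, \eqref{split} and \eqref{frame}, we obtain
\begin{multline}\label{morawetz}
\tfrac12I(s)+J(s)=-\int v\,\nabla\varphi\cdot\nabla v-\int k\,(\partial_r\zeta)\,S^0_{rr}\\
-\int h\cdot A^0(\nabla V+Z)-\int f_0\Bigl(\varphi v+\frac{h\cdot\nabla v}N\Bigr).
\end{multline}
When $p=0$, one first removes a disc $D(0,t)$. By \eqref{kbound}, the resulting boundary terms are controlled by $t\int_{|z|=t}(N^2v^2+|\nabla v|^2)$ and its square root. Since $N^2v^2+|\nabla v|^2$ is integrable, they tend to $0$ along a sequence $t\to0$.

We estimate the right side of \eqref{morawetz}, using
\begin{equation}\label{gradphi}
\nabla\frac k{rN}=-\frac k{rN}\Bigl(\frac{ak}r\,\er+\nabla V+Z\Bigr).
\end{equation}
There are four kinds of terms.

\emph{The source term.} We have $\varphi\lesssim1$ and $|h|/N\lesssim\ell_*$. By Lemma \ref{l:source} this term is $O(\cR)$.

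\emph{Terms containing $Z$ or $\nabla\zeta$.} They are absent if $p=0$. Otherwise they are $O(|p|^{-1}\int_{D(0,2|p|)}E)$.

\emph{Terms containing $\nabla V$.} The radius $r$ is monotone on each of two halves of any line, and $\er$ turns through an angle of at most $\pi$ along it. So \eqref{force} applies to $h$. The field $(A^0-A)h$ is supported in $|z|\le2\ell_0$, and it is $O(E)$ by \eqref{kbound}. By \eqref{gradV} it contributes $O(\eps\cM)$. There remains $\int\varphi\,|v|\,|\nabla v|\,|\nabla V|$. For $|z|\ge\ell_0$ we have $|v||\nabla v|\lesssim E$, so \eqref{kbound} and \eqref{lower} give $O(\eps\cM)$. For $|z|\le\ell_0$ the integrand is $O(\eps B^2\ell_0^{-1}|z|^{-1})$, which gives $O(\eps B^2)$. Altogether these terms are $O(\eps\cQ)$.

\emph{The first term of \eqref{gradphi}.} By \eqref{kbound},
\[
\frac k{rN}\cdot\frac kr\lesssim\Lambda^{-\kappa^2}\Bigl(1+\frac rs\Bigr)^{-\kappa^2}\frac kr\lesssim\Lambda^{-\kappa^2}\sum_{j\ge0}2^{-j\kappa^2}k'_{2^js}\,.
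\]
Since $|v||\nabla v|\le E/(N\ell)$, its contribution is $O(\Lambda^{-\kappa^2}I^*)$, where $I^*=\sup_{s\ge\Lambda\ell(p)}I(s)$. This supremum is finite, as $k'/N\lesssim1$ on the support of $\zeta$.

We take the supremum over $s$, and fix $\Lambda$ so large that the last contribution is absorbed. The result is
\begin{equation}\label{Istar}
I^*+J(\Lambda\ell(p))\lesssim\cR+|p|^{-1}\int_{D(0,2|p|)}E\,,
\end{equation}
where the last term is omitted if $p=0$.

By \eqref{Nsize}, on the support of $\zeta$ the weight $k_s'/(N\ell)$ is $\gtrsim1/s$ for $s/2\le r\le s$. When $s=\Lambda\ell(p)$ the same is true for all $r\le s$. Summing over dyadic annuli, we find that $\int_{D(p,t)}E\lesssim tI^*$ whenever $t\ge\ell(p)$ and $\zeta=1$ on $D(p,t)$.

Taking first $p=0$, we get $\int_{D(0,t)}E\lesssim\cR t$ for all $t\ge\ell_0$. The right side of \eqref{Istar} is therefore $O(\cR)$ for every center. This proves \eqref{angular}. It also proves $\int_{D(p,t)}E\lesssim\cR t$ when $|p|\ge4\ell_0$ and $\ell(p)\le t\le|p|/4$. For any other disc with $t\ge\ell(p)$ we have $|p|+\ell_0\lesssim t$, so that disc lies in some $D(0,Ct)$ with $Ct\ge\ell_0$. Hence $\cM\lesssim\cR$.
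\end{proof}

To bound the flux we use a multiplier which jumps across a ray.

\begin{lemma}\label{l:ray}
Let $p$ be a center, $\tau$ a unit vector, and $t>0$. If $p\ne0$, assume $t\le|p|/4$. Then
\[
\Bigl|\int_0^t\Bigl(1-\frac rt\Bigr)A(p+r\tau)\tau\,dr\Bigr|\lesssim\cR+B^2.
\]
\end{lemma}

\begin{proof}
By \eqref{pointwise}, the integral of $|A|$ over the part $r\le2\Lambda\ell(p)$ of the ray is $O(B^2)$. So we may assume $t\ge2\Lambda\ell(p)$, and replace the weight by
\[
k(r)=\bigl(1-r/t\bigr)_+\Bigl(1-\chi\Bigl(\frac r{\Lambda\ell(p)}\Bigr)\Bigr).
\]
On its support $v=w$, $\zeta=1$, $N\approx1/\ell$ and $r\approx d_p$. Let $\theta=0$ be the direction $\tau$. For $\theta_0\in\R$ put $H(\theta)=\chi(\theta)\cos(a\theta+\theta_0)$. Define
\[
h=k(r)\bigl(H\er+a^{-1}H'\et\bigr)
\]
on the half plane $0<\theta<\pi$, and $h=0$ elsewhere. We pair \eqref{momentum} with $h$ on the half plane. The boundary term is a component of $\int kA\tau\,dr$, and every component arises for some $\theta_0$. It is therefore enough to bound the interior terms.

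The source term is $O(\cR+B^2)$ by Lemma \ref{l:source}. The term with $Z$ is $O(\cM)$, and the term with $\nabla V$ is $O(\eps\cF)$ by \eqref{force}. In \eqref{frame}, the first two terms give $O(\int|k'|E)=O(\cM)$, and the third vanishes by the choice of $h$. The fourth is
\[
\frac{k\,\Gamma(\theta)}{rN}\Bigl(|\et\cdot\nabla w|^2+\tfrac12\bigl(N^2w^2-|\nabla w|^2\bigr)\Bigr),\qquad\Gamma=a^{-1}H''+aH\,,
\]
where $\Gamma$ is smooth and supported in $[1,2]$. Its first part has integral $O(\cR)$ by \eqref{angular}. For the second part we use \eqref{lagrange} with $\varphi=k\Gamma/(2rN)$. This function satisfies
\[
|\varphi|\lesssim1\,,\qquad|\nabla\varphi|\lesssim\frac\ell{d_p}\Bigl(\frac1{d_p}+|\nabla V|\Bigr),
\]
so \eqref{lower} and Lemma \ref{l:source} give $O(\cM+\cR+B^2)$. Since $\cM+\eps\cF\lesssim\cR$, the lemma follows.
\end{proof}

We can now finish the proof of Proposition \ref{p:flow}. Consider first a segment $[0,q]$, and let $t=|q|$. If $t\le4\ell_0$, its flux is $O(B^2)$ by \eqref{pointwise}. Otherwise we use the identity
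\[
1=4\Bigl(1-\frac rt\Bigr)-3\Bigl(1-\frac{4r}{3t}\Bigr)_++\Bigl(1-\frac{4(t-r)}t\Bigr)_+\,,\qquad0\le r\le t\,.
\]
Lemma \ref{l:ray} applies to the first two weights with center $0$, and to the third with center $q$. So the flux across every segment from the origin is $O(\cR+B^2)$.

For a general segment $[p,q]$, integrate \eqref{momentum} over the triangle with vertices $0,p,q$. The boundary terms are the fluxes across the three sides, and two of these have just been bounded. By \eqref{polar} with $y=0$, the term $\beta Az/|z|^2$ gives an angular integral of fluxes across segments from the origin. The term $A\nabla V$ gives $O(\eps\cF)$ by \eqref{force}, and the source gives $O(\cR+B^2)$. If $0,p,q$ are collinear, the bound follows directly from the radial case. Thus $\cF\lesssim\cR+B^2$.\qed

\section{Bush counting}\label{s:count}

In this section we prove Proposition \ref{p:count}. We replace $\log|z|$ by $U_0(z)$ in the definition of $N$, which changes nothing on the support of $w$. Then $W=\log N$ is, up to a constant, the logarithmic potential of a smooth compactly supported measure, and $\|\Delta W\|_{L^1}\lesssim1$.

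The determinant of $S$ measures the overlap of energy travelling in different directions. We first bound its integral in terms of the flux.

\begin{lemma}\label{l:det}
We have $\bigl|\int\det S\,dz\bigr|\lesssim\cQ^2$.
\end{lemma}

\begin{proof}
Write $z=(x_1,x_2)$, and regard the columns of $S$ as complex numbers $S_1=S_{11}+iS_{12}$ and $S_2=S_{12}+iS_{22}$. The columns of $A$ are then $-iS_2$ and $iS_1$, and $\det S=\im(\overline{S_1}S_2)$. Equation \eqref{momentum} becomes
\[
(\partial_1-i\partial_2W)S_1+(\partial_2+i\partial_1W)S_2=G\,,
\]
where $\|G\|_{L^1}\lesssim\cQ$ by Lemma \ref{l:source}. We pass to a frame which is parallel along horizontal lines. Let
\[
\Theta=\int_{-\infty}^{x_1}\partial_2W\,dx_1'\,,\qquad\gamma=\partial_1W+\partial_2\Theta=\int_{-\infty}^{x_1}\Delta W\,dx_1'\,,
\]
and put $P_j=\exp(-i\Theta)S_j$. Then
\begin{equation}\label{gauge}
\partial_1P_1+(\partial_2+i\gamma)P_2=\exp(-i\Theta)\,G\,.
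\end{equation}
Since $\int|x_2|(x_1^2+x_2^2)^{-1}dx_1\le\pi$, the variation of $\Theta$ along each horizontal line is $O(1)$. Integration by parts therefore shows that
\[
F(x_1,x_2)=\frac12\int\operatorname{sgn}(x_1-x_1')\,P_2(x_1',x_2)\,dx_1'
\]
satisfies $|F|\lesssim\cF$. Now $\partial_1F=P_2$, and the $P_j$ are compactly supported functions in $W^{1,4}$. So by \eqref{gauge},
\begin{align*}
\int\det S&=\im\int\overline{P_1}\,\partial_1F=-\im\int\overline{\partial_1P_1}\,F\\
&=\im\int\overline{\partial_2P_2}\,F-\frac12\int\gamma\,\partial_1|F|^2+O(\cF\cQ)\,.
\end{align*}
The kernel defining $F$ is antisymmetric, so
\[
\frac d{dx_2}\,\im\int\overline{P_2}\,F\,dx_1=2\im\int\overline{\partial_2P_2}\,F\,dx_1\,.
\]
Hence the first term above vanishes. The second equals
\[
\frac12\int\Delta W\,\bigl(\,|F(x_1,x_2)|^2-|F(+\infty,x_2)|^2\bigr)\,dz\,,
\]
which is $O(\cF^2)$.
\end{proof}

The function $\det S$ has no sign. The next identity shows that its integral nevertheless controls $\nabla e$.

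\begin{lemma}\label{l:bochner}
With $X=N^{-2}|\nabla w|^2$, and all integrals taken with respect to $dz$,
\begin{equation}\label{bochner}
\int|\nabla e|^2=8\int\det S+\int X^2\Delta W+2\int f\,\bigl(N^{-2}\nabla w\cdot\nabla X-we\bigr)\,.
\end{equation}
\end{lemma}

\begin{proof}
In this proof only, differential operators, inner products and integrals refer to the smooth metric $N^2|dz|^2$, whose curvature is denoted by $K$. Thus $X=|\nabla w|^2$, $e=w^2+X$, and $\Delta w+w=\tilde f$ with $\tilde f=N^{-2}f$. Both sides of \eqref{bochner} are continuous in $w\in W^{2,4}$, so we may assume that $w$ is smooth.

Let $\mathcal H$ be the Hessian of $w$, so that $\nabla X=2\mathcal H\nabla w$. Set
\[
Y=\bigl((\tr\mathcal H)I-\mathcal H\bigr)\nabla w=\tilde f\,\nabla w-\tfrac12\nabla e\,.
\]
Bochner's formula states that $\dv Y=2\det\mathcal H-KX$. By the Cayley--Hamilton theorem, $\langle Y,\nabla X\rangle=2X\det\mathcal H$. Hence $\langle Y,\nabla X\rangle=X\dv Y+KX^2$, and integration gives $2\int\langle Y,\nabla X\rangle=\int KX^2$. That is,
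\[
\int\langle\nabla e,\nabla X\rangle=2\int\tilde f\,\langle\nabla w,\nabla X\rangle-\int KX^2.
\]
On the other hand $\Delta(w^2)=2(X-w^2)+2\tilde fw$, so that
\[
\int\langle\nabla e,\nabla(w^2)\rangle=2\int(w^4-X^2)-2\int\tilde fwe\,.
\]
We add the two equalities and return to Euclidean notation. The area element is $N^2dz$, the Dirichlet integral is unchanged, and $KN^2$ is minus the Euclidean Laplacian of $W$. The eigenvalues of $S$ are $\frac12N(w^2\pm X)$, so $4\det S=N^2(w^4-X^2)$. This gives \eqref{bochner}.
\end{proof}

The first term on the right of \eqref{bochner} is $O(\cQ^2)$ by Lemma \ref{l:det}. The second is $O(B^4)$, since $X\lesssim B^2$. In the third we substitute $\nabla X=\nabla e-2w\nabla w$. By \eqref{pointwise} and Lemma \ref{l:source}, it is bounded by a multiple of
\[
B\,\|N^{-1}f\|_{L^2}\|\nabla e\|_{L^2}+B^2\int|f|\,e^{\frac12}\lesssim\cQ\,\|\nabla e\|_{L^2}+\cQ^2.
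\]
Since $\|\nabla e\|_{L^2}$ is finite, we conclude that $\|\nabla e\|_{L^2}\lesssim\cQ$. This proves Proposition \ref{p:count}, and completes the proof of Theorem \ref{t:main}.\qed

\section{Results for planar domains}\label{s:domain}

A bounded Jordan domain has \emph{bounded boundary rotation} if its boundary is rectifiable and the tangent angle is a function of bounded variation. Examples are convex domains and Jordan domains with piecewise $C^2$ boundary.

\begin{theorem}\label{t:domain}
Let $\Omega\subset\R^2$ be a Jordan domain of bounded boundary rotation, all of whose interior angles are positive. Then \eqref{high} and \eqref{low} hold for the spectral clusters of the Neumann Laplacian on $\Omega$, and for those of the Dirichlet Laplacian. In particular, they hold on every bounded convex domain.
\end{theorem}

\begin{proof}
Let $\Phi$ map the unit disc $\mathbb D$ conformally onto $\Omega$. We use Paatero's extension of the Schwarz--Christoffel formula; see \cite[Chapter 3]{Po}. It states that
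\[
\log|\Phi'(z)|=\log|\Phi'(0)|-\frac1\pi\int_{|y|=1}\log|z-y|\,d\sigma(y)\,,
\]
where $\sigma$ is the finite signed measure given by the change of the tangent angle. Its total mass is $2\pi$, and $\sigma(\{y\})$ equals $\pi$ minus the interior angle at $\Phi(y)$.

Define $\frac12\log\rho$ by the right side for all $z$. Then $\rho(1/\bar z)=|z|^4\rho(z)$. So $\rho\,|dz|^2$ is a metric on the Riemann sphere which is invariant under reflection in the unit circle. Its curvature is $\omega=2\sigma$, and every atom of $\omega$ is less than $2\pi$. Theorem \ref{t:main} therefore applies to this metric.

Composition with $\Phi$ preserves the Dirichlet integral, and carries $L^p(\Omega)$ isometrically to $L^p(\mathbb D,\rho\,dz)$. Since $\rho\in L^q(\mathbb D)$ for some $q>1$, the Poincar\'e and Sobolev inequalities show that it identifies $H^1(\Omega)$ with $H^1(\mathbb D)$, and $H^1_0(\Omega)$ with $H^1_0(\mathbb D)$. By reflection, these spaces correspond respectively to the even and the odd $H^1$ functions on the sphere. Even and odd functions are orthogonal, both in $L^2(\rho\,dz)$ and for the Dirichlet form. Hence each Neumann or Dirichlet eigenfunction of $\Omega$ extends to an eigenfunction on the sphere with the same frequency. The extension multiplies $L^p$ norms by $2^{1/p}$, and the theorem follows.
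\end{proof}

\end{document}
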